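# Random Toeplitz and Hankel matrices are invertible, and a conjecture of Elkies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an $n\times n$ Hankel, Toeplitz or symmetric Toeplitz matrix built from independent random signs is singular with probability at most $C\exp(-cn^{1/10})$. This follows from a universality theorem for the rank of Hankel matrices with biased entries over finite fields. That theorem proves Elkies's conjecture on square Hankel matrices for all prime fields. For other finite fields we determine exactly when the i.i.d. form of the conjecture holds.

## 1. Introduction

### Known results

Let $H_{m,n}=(a_{i+j})_{0\le i<m,\,0\le j<n}$, where $m\ge n$, and put $N=m+n-1$. If the $a_i$ are independent and uniform in $\mathbb F_q$, Daykin [D] showed that $\mathbb P(\operatorname{rank}H_{m,n}\le\rho)=q^{2\rho-N}$ for $0\le\rho<n$. See [DG, Y] for refinements with prescribed initial entries.

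For non-uniform entries, the best result I know is due to Elkies [E]. For i.i.d. entries with law $\mu$, he proved that $\mathbb P(\det H_{n,n}=0)\to1/q$ provided $\|\hat\mu\|_1<\sqrt q$. Over $\mathbb F_2$ this requires both probabilities to exceed $1-2^{-1/2}$. For random signs it fails modulo every odd prime. Elkies conjectured the same limit whenever $\mu$ is not supported on a point or on a dilate of a proper subfield. He also stated a version for rectangular matrices and non-identical laws.

In characteristic zero, singularity is well understood for matrices with independent entries [K, T, HSW] and for symmetric matrices [CJMS]. There are also results for circulant matrices [Me] and certain rectangular Toeplitz matrices [MM]. For square Hankel or Toeplitz matrices with fair $0/1$ entries, reduction modulo 2 gives the bound $1/2$. I know of no earlier bound tending to zero.

### New results

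**Theorem 1.** Let the $a_i$ be i.i.d., non-constant, and valued in a finitely generated subring of $\mathbb C$ (for example, integer-valued or finitely supported). Each of the $n\times n$ matrices $(a_{i+j})$, $(a_{i-j})$, $(a_{|i-j|})$ is singular with probability at most $C\exp(-cn^{1/10})$, where $C,c>0$ depend only on the law.

I do not claim that $1/10$ is optimal. The true decay for signs is presumably exponential.

Fix $0<\kappa\le1/2$. Call a law $\mu$ on $k=\mathbb F_q$ *$\kappa$-spread* if $\mu(b+\gamma k_0)\le1-\kappa$ whenever $b,\gamma\in k$ and $k_0$ is $\{0\}$ or a proper subfield. For prime $q$ this says only that all atoms are at most $1-\kappa$.

**Theorem 2.** If $a_0,\dots,a_{N-1}\in\mathbb F_q$ are independent and $\kappa$-spread, then for $0\le\rho<n$,
$$\big|\mathbb P(\operatorname{rank}H_{m,n}\le\rho)-q^{2\rho-N}\big|\le CN^Ce^{-\delta N}.$$
Here $C$ is absolute and $\delta=\delta(q,\kappa)>0$. For prime $q$, $\delta\ge c(\kappa)(\log q)^{-9}$.

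For prime $q$ this proves Elkies's conjecture, including non-identical laws, whenever $m\le(1+c)n$ for some $c=c(q,\kappa)>0$. He allowed any bounded ratio $m/n$, but some restriction is necessary. For non-uniform $\mu$ and large $m/n$, a single constant sequence has probability much larger than $q^{2n-N}$.

**Theorem 3.** Let the $a_i$ be i.i.d. in $\mathbb F_q$, with support $\Sigma$ containing distinct points $b,b'$. Let $k_0$ be the field generated by $(\Sigma-b)/(b'-b)$. Then
$$\lim_{n\to\infty}\mathbb P(\det H_{n,n}=0)=\begin{cases}|k_0|^{-1}&\text{if }b/(b'-b)\in k_0,\\ |k_0|^{-2}&\text{otherwise.}\end{cases}$$

Thus the only exceptions to Elkies's i.i.d. conjecture come from translates of dilates of subfields $k_0$ with $[k:k_0]\ge3$.

### Method

As in the work of Yiasemides [Y] on lattice point variances, the kernels of all Hankel matrices attached to one sequence are generated by two characteristic polynomials (see also [HR]), and moments can be computed exactly by counting kernel vectors. These two generators correspond to a reduced lattice basis, which performs a random walk as entries are appended. Kernel counting gives a variance bound for this walk.

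To use that bound, we show that the walk reaches almost full dimension. The scheme of positive dimension, dimension growth and a final $L^2$ estimate comes from [BFLM, BH, BHZ]. The link between digit measures and random walks comes from [SW]. Those works concern real groups. Here we prove a projection theorem in positive characteristic, with polylogarithmic dependence on $q$ when $q$ is prime. Its proof borrows the use of Balog–Szemerédi–Gowers from [B] and ends with a Kaufman-type double count.

## 2. Kernels and lattices

Put $P=\log q$ and $\mathcal O=k[[x]]$. The coefficients of an element of $\mathcal O$ are its *digits*. Let $v$ be the valuation on $k((x))$, extended to vectors by taking the minimum. Fix any $t$ with $v(t)=-1$ and put $R=k[t]$.

A *lattice* is the $R$-span of a basis of the row space $k((x))^2$. Every lattice has a reduced basis [Ma], that is,
$$\Lambda=(t^{-d_1}R\times t^{-d_2}R)\,h,\qquad h\in GL_2(\mathcal O),\quad d_1\ge d_2 .$$
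Hence
$$\dim_k(\Lambda\cap x^m\mathcal O^2)=(d_1-m+1)_++(d_2-m+1)_+ .\tag{1}$$
So $d_1$ is the largest valuation of a nonzero vector, and $d_1+d_2$ is the valuation of the determinant. The *height* is $\operatorname{ht}\Lambda=d_1-d_2$.

Define
$$\mathbf s_n(w)=\begin{pmatrix}x^n&w\\0&1\end{pmatrix},\qquad u(w)=\mathbf s_0(w),\qquad \Lambda_n=\Lambda_0\,\mathbf s_n\Big(\sum_{i<n}a_ix^i\Big).$$
Then $\Lambda_{n+\ell}=\Lambda_n\mathbf s_\ell(w)$, where $w=\sum_{i<\ell}a_{n+i}x^i$.

**Theorem 4.** Let $a_0,a_1,\dots$ be independent and $\kappa$-spread, and let $\operatorname{ht}\Lambda_0\le2$. For $d\ge1$ with $d\equiv\operatorname{ht}\Lambda_0+N\pmod 2$,
$$\big|\mathbb P(\operatorname{ht}\Lambda_N\ge d)-q^{1-d}\big|\le CN^Ce^{-\delta N},$$
with $C,\delta$ as in Theorem 2.

We first deduce the other theorems.

**Proof of Theorem 2.** Take $t=1/x$, $\Lambda_0=R\times tR$ and $w=\sum_{i<N}a_ix^i$. The vectors of $\Lambda_N$ are $(x^NE,\,wE+E')$ with $E=\sum e_jt^j\in R$ and $E'\in tR$. Such a vector lies in $x^m\mathcal O^2$ exactly when $\deg E<n$, the polynomial $E'$ cancels the polar part of $wE$, and $\sum_ja_{i+j}e_j=0$ for $0\le i<m$. Thus
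$$\ker H_{m,n}\cong\Lambda_N\cap x^m\mathcal O^2.\tag{2}$$
Here $d_1+d_2=N-1$, so $d_2<m$. By (1), the rank is at most $\rho$ exactly when $\operatorname{ht}\Lambda_N\ge N+1-2\rho$. ∎

**Proof of Theorem 3.** Scale so that $b'-b=1$. The variables $a_i-b$ are $\kappa$-spread in $k_0$ for some $\kappa>0$. If $b\in k_0$, so are the $a_i$, and Theorem 2 applies over $k_0$.

Otherwise let $H'$ be the Hankel matrix of the $a_i-b$. We have
$$\det H_{n,n}=\det H'+b\,\mathbf 1^T\operatorname{adj}(H')\mathbf 1,$$
which vanishes only when both terms do. Since $H'$ is symmetric, this happens exactly when $\ker H'$ contains a nonzero vector with coordinate sum zero. Work over $k_0$ with $\Lambda_0=(t-1)R\times tR$. As in (2), the condition becomes $d_1(\Lambda_{2n-1})\ge n$. Since $d_1+d_2=2n-3$, this means $\operatorname{ht}\Lambda_{2n-1}\ge3$. Apply Theorem 4. ∎

**Proof of Theorem 1.** Choose two atoms $b\ne b'$, and adjoin $(b-b')^{-1}$ to the ring. By the Nullstellensatz the enlarged ring maps to a number field. By the prime ideal theorem, for large $n$ it therefore maps to $\mathbb F_p$ for a prime $p$ with $1\le p/\exp(n^{1/10})\le2$. The reduced entries are $\kappa$-spread with $\kappa$ independent of $p$. Theorem 2 gives the Hankel case, and reversing columns gives the Toeplitz case.

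For $(a_{|i-j|})$ over $\mathbb F_p$, take $t=x+x^{-1}$ and $w=a_0/2+\sum_{0<i<n}a_ix^i$. A nonzero kernel contains a nonzero symmetric or antisymmetric vector $(e_j)$. Put $E=\sum e_jx^{j-(n-1)/2}$, so that $E(1/x)=\pm E(x)$. Let $-E'$ be the part of $wE$ with exponents at most $(n-1)/2$.

The kernel equations say that $(w(x)+w(1/x))E$ has no terms with exponent in $[-\frac{n-1}2,\frac{n-1}2]$. Equivalently, $E'(1/x)=\mp E'(x)$. Also $(E,E')\mathbf s_n(w)$ has valuation at least $(n+1)/2$. Up to interchanging the two factors,

- $(E,E')\in R\times(x^{-1}-x)R$ if $n$ is odd;
- $x^{1/2}(E,E')\in(1+x)R\times(1-x)R$ if $n$ is even.

In either case $\operatorname{ht}(\Lambda_0\mathbf s_n(w))\ge2$ for one of two fixed lattices of height at most 1. By Theorem 4 this has probability at most $2/p+2Cn^Ce^{-\delta n}$. ∎

The rest of the paper proves Theorem 4.

## 3. Heights and a variance bound

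For a parameter $L\ge1$, chosen later, put
$$D=\lceil4L/\kappa\rceil+2,\qquad\Delta=DP.$$
Implied constants are absolute unless stated otherwise. Let $G=SL_2(\mathcal O)$, and let $G_r$ be the kernel of reduction modulo $x^r$.

The stabiliser of $t^{-d_1}R\times t^{-d_2}R$ in $G$ is $SL_2(k)$ if $d_1=d_2$. Otherwise it consists of lower triangular matrices with diagonal entries in $k^*$ and lower entry a polynomial in $1/t$ of degree at most $d_1-d_2$. Consequently
$$\operatorname{ht}\Lambda<D\ \Longrightarrow\ |\operatorname{Stab}_G\Lambda|\le q^{D+2}\text{ and }G_D\text{ acts freely on }\Lambda G.\tag{3}$$
The possible values of $\Lambda_n$ have the same determinant up to $k^*$. So those of a given height lie in a single $G$-orbit.

**Lemma 5.** The height changes by $\pm1$ at each step, and $\mathbb P(\max_{n\le N}\operatorname{ht}\Lambda_n\ge D)\le Ne^{-4L}$.

*Proof.* A step $(y,z)\mapsto(xy,ay+z)$ raises $d_1+d_2$ by 1 and raises each valuation by 0 or 1. A given nonzero vector gains valuation for at most one value of $a$. If it does not gain, it cannot gain at the next step.

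At positive height the vector of maximal valuation is unique up to $k^*$. So a rise from positive height has conditional probability at most $1-\kappa$, and a fall ending at positive height is followed by another fall. The first visit to height $D$ is therefore preceded by $D-2$ consecutive rises from positive heights. ∎

**Lemma 6.** Let $w$ be uniform modulo $x^n$. If $1\le d\le n-\operatorname{ht}\Lambda$ and $d\equiv n+\operatorname{ht}\Lambda\pmod2$, then $\mathbb P(\operatorname{ht}(\Lambda\mathbf s_n(w))\ge d)=q^{1-d}$.

*Proof.* Let $d_1,d_2$ belong to $\Lambda$. Put $\Lambda'=\Lambda\mathbf s_n(w)$ and $m=(d_1+d_2+n+d)/2$. The event is $d_1(\Lambda')\ge m$, and always $d_2(\Lambda')<m$. With $\mathcal N(m)=\mathbb E|\Lambda'\cap x^m\mathcal O^2|$, formula (1) gives
$$(q-1)\,\mathbb P(d_1(\Lambda')<m)=q\mathcal N(m+1)-\mathcal N(m).$$
Let $c_i$ count the $(y,z)\in\Lambda$ with $v(y)=i\le v(z)$. For $m-n\le i<m$, the product $wy$ is uniform in $x^i\mathcal O/x^m\mathcal O$. Since $m>d_1$, summing over vectors gives
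$$\mathcal N(m)=1+\sum_{i\ge m-n}c_iq^{i-m},$$
and likewise for $m+1$. The required probability is thus $c_{m-n}q^{-n}/(q-1)$. Finally $m-n\le d_2$, so $c_{m-n}=(1-q^{-1})q^{d_1+d_2-2(m-n)+2}$. ∎

**Lemma 7.** Let $w$ have $r\ge8$ independent $\kappa$-spread digits, and put $f(\Lambda)=\mathbb P(\operatorname{ht}(\Lambda\mathbf s_r(w))\ge d)$. Then $f$ is $G_r$-invariant. If $1\le d\le r/8$, $\operatorname{ht}\Lambda\le r/8$ and $d\equiv r+\operatorname{ht}\Lambda\pmod 2$, then
$$\int_G|f(\Lambda h)-q^{1-d}|^2\,dh\le e^{-\kappa r/8}.$$

*Proof.* Let $\chi(h,w)$ be the indicator of $\operatorname{ht}(\Lambda h\mathbf s_r(w))\ge d$. It depends only on the column module
$$h\mathbf s_r(w)\mathcal O^2=x^r\mathcal O^2+\mathcal O\,h(w,1)^T.$$
This proves invariance. Replacing $h$ by $hu(z)$ with $z$ uniform, Lemma 6 gives $\int\chi(h,w)\,dh=q^{1-d}$.

Now suppose $z=w'-w$ has valuation $j\le r/8$. Replace $h$ by $hu(w)\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)u(-w)$, with $c$ uniform in $x\mathcal O$. This fixes $\chi(h,w)$ and replaces $w'$ by $w+z/(1+cz)$, which is uniform in $w'+x^{2j+1}\mathcal O$. Lemma 6 applies to the last $r-2j-1$ steps, because $d+\operatorname{ht}\Lambda+4j+2\le r$. So $\chi(\cdot,w)$ and $\chi(\cdot,w')$ are uncorrelated.

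The variance is therefore at most $\mathbb P(v(w-w')>r/8)\le e^{-\kappa r/8}$, for independent copies $w,w'$. ∎

## 4. A sum-product lemma

Let $M=\mathcal O/x^\ell\mathcal O$, where $\ell=2m$ is divisible by 4. Call a subset of $M$ *$(\lambda,K)$-thin* if it meets each coset of $x^iM$ in at most $Ke^{\lambda(\ell-i)}$ points, for $0\le i\le\ell$. Multiplying by an element of valuation $j$ gives a $(\lambda,Kq^j)$-thin set, provided $0\le\lambda\le P$.

**Lemma 8.** Let $0<\varepsilon\le1$, $K\ge2$, $0\le\lambda\le P-\varepsilon$ and $\beta\ge\varepsilon$. Let $\omega\in M$ have independent $\kappa$-spread digits. Let $\eta_1,\eta_2,\eta_3\in x\mathcal O$ satisfy $q^{v(\eta_1-\eta_2)},q^{v(\eta_1-\eta_3)}\le K$. Put
$$\theta(\omega)=\Big(\frac{1+\eta_1\omega}{1+\eta_2\omega}\Big)^\sigma,\qquad\phi(\omega)=\frac{1+\eta_1\omega}{1+\eta_3\omega},$$
where $\sigma=1$, or $\sigma=2=\operatorname{char}k$. Suppose $A$, $B$ and all the sets $E_\omega$ are $(\lambda,K)$-thin, $Z$ is $(\beta,K)$-thin, and
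$$\mathbb E\,\#\{(a,b,z)\in A\times B\times Z:\ a+\theta(\omega)b+\phi(\omega)z\in E_\omega\}\ge K^{-1}e^{(2\lambda+\beta)\ell}.$$
Then $\log K\ge c_1\ell$, where $c_1=c_1(q,\kappa,\varepsilon)>0$. For prime $q$, $c_1\ge c(\kappa,\varepsilon)P^{-2}$.

*Proof.* Write $X\lesssim Y$ for $X\le K^{O(1)}Y$, and $X\approx Y$ if also $Y\lesssim X$. Put $n_1=e^{\lambda\ell}$ and $n_2=e^{\beta\ell}$. We use four standard facts [TV].

- *Ruzsa's triangle inequality:* $|X-X'||Y|\le|X-Y||Y-X'|$.
- *Plünnecke–Ruzsa:* if $|X+Y|\le K'|X|$, then the iterated sumsets satisfy $|iY-jY|\le K'^{\,i+j}|X|$.
- *Ruzsa's covering lemma:* under the same hypothesis, $Y$ is covered by at most $K'$ translates of $X-X$.
- *Balog–Szemerédi–Gowers:* suppose $|X|\approx|Y|\approx n_1$, and $\gtrsim n_1^2$ pairs have their sum in a set of size $\lesssim n_1$. Then there are subsets $X',Y'$ of size $\approx n_1$ with $|X'+Y'|\lesssim n_1$.

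**Step 1: structure for a single $\omega$.** On a set $W$ of probability $\gtrsim1$, the count is $\gtrsim n_1^2n_2$. Fix $\omega\in W$ and let
$$\rho_1(y)=\#\{a:a+y\in E_\omega\},\qquad\rho_2(y)=\#\{(b,z):\theta b+\phi z=y\}.$$
Since $\theta$ is a unit, $\rho_i\lesssim n_i$ and $\sum\rho_i\lesssim n_1n_i$. Also $\sum\rho_1\rho_2\gtrsim n_1^2n_2$. So there is a set $Y$ of size $\approx n_1$ on which $\rho_1\gtrsim n_1$ and $\rho_2\gtrsim n_2$.

Balog–Szemerédi–Gowers gives $A_\omega\subset A$ and $Y'\subset Y$ of size $\approx n_1$ with $|A_\omega+Y'|\lesssim n_1$. There are $\gtrsim n_1n_2$ pairs $(b,z)$ with $\theta b+\phi z\in Y'$. The largest row and largest column of this set of pairs give $B_\omega\subset B$ and $Z_\omega\subset Z$ with
$$|B_\omega|\approx n_1,\quad|Z_\omega|\approx n_2,\quad|A_\omega+\theta B_\omega|\lesssim n_1,\quad|A_\omega+\phi Z_\omega|\lesssim n_1.$$

**Step 2: a common approximate group.** Apply Cauchy–Schwarz to the sets $A_\omega\times B_\omega$. It gives one of them, $A_0\times B_0$, and a set $W'\subset W$ of probability $\gtrsim1$ on which $|A_\omega\cap A_0|\approx|B_\omega\cap B_0|\approx n_1$.

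For sets of size $\approx n_1$, write $X\sim Y$ if $|X-Y|\lesssim n_1$. By the first two facts this relation is transitive, is equivalent to $|X+Y|\lesssim n_1$, and implies $X\sim X$. Passing through the intersections gives, for $\omega\in W'$,
$$A_0\sim A_\omega\sim\theta(\omega)B_\omega\sim\theta(\omega)B_0.$$
The triangle inequality also gives $|A_0+\phi(\omega)Z_\omega|\lesssim n_1$.

Put $S=A_0-A_0$ and $4S=S+S+S+S$. By the covering lemma, for $\omega\in W'$,
$$4S,\ \ \theta(\omega)B_0,\ \ \phi(\omega)Z_\omega\quad\text{are each covered by }\lesssim1\text{ translates of }S.\tag{4}$$
By thinness $A_0$ meets $\gtrsim e^{\lambda i}$ cosets of $x^iM$. Since $|A_0+4S|\lesssim n_1$, it follows that
$$|4S\cap x^iM|\lesssim e^{\lambda(\ell-i)}.\tag{5}$$

Put $T=(S-S)\cap x^mM$. A subset of $x^mM$ covered by some number of translates of $S$ is covered by equally many translates of $T$. In particular $T+T$ is covered by $\lesssim1$ translates of $T$.

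We also record a linearisation. Among $\omega,\omega'$ with the same prescribed first $i$ digits,
$$\frac{1+\eta_1\omega}{1+\eta_j\omega}-\frac{1+\eta_1\omega'}{1+\eta_j\omega'}=\frac{(\eta_1-\eta_j)(\omega-\omega')}{(1+\eta_j\omega)(1+\eta_j\omega')}\equiv\tau_j(\omega-\omega')\pmod{x^{2i}}.\tag{6}$$
Here $j\in\{2,3\}$, the element $\tau_j$ depends only on the prescribed digits, and $q^{v(\tau_j)}\le K$.

**Step 3: multiplication by constants.** For $\gamma\in k$, let $\|\gamma\|$ be the logarithm of the least number of translates of $T$ covering the dilate $\gamma T$. Then
$$\|\gamma\gamma'\|\le\|\gamma\|+\|\gamma'\|,\qquad\|\gamma+\gamma'\|\le\|\gamma\|+\|\gamma'\|+O(\log K).$$
We claim that
$$\max_{\gamma\in k}\|\gamma\|\le H\log K,\tag{7}$$
where $H\ge1$ is $O(P)$ for prime $q$ and $O_{q,\kappa}(1)$ in general. For prime $q$ this follows from binary expansion.

For general $q$, constants in the rest of this step may depend on $q$ and $\kappa$. Consider the $n_0=\lceil C_2\log K\rceil$ digit positions starting at $m/\sigma$, with $C_2$ large. We may assume $n_0\le m/4$, since otherwise the lemma holds. On a set $\mathcal I$ of at least $2^{-q}n_0$ of these positions, the set $\Sigma$ of atoms of mass at least $\kappa/q$ is the same. Fix distinct $b_0,b_1\in\Sigma$. By spreadness, the ratios $\gamma=(b_2-b_0)/(b_1-b_0)$ with $b_2\in\Sigma\setminus\{b_0\}$ generate $k$. So do their $\sigma$-th powers. It suffices to show $\|\gamma^\sigma\|=O(\log K)$ for each such $\gamma$.

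Fix the digits outside $\mathcal I$ so that $W'$ still has probability $\gtrsim1$, and take two independent samples $\omega,\tilde\omega$. They can be generated as follows. Declare each position in $\mathcal I$ *free*, independently, with probability $(\kappa/q)^2$. At a free position, choose the pair of digits uniformly from $\{b_0,b_1\}\times\{b_0,b_2\}$. At the others, use the residual law.

If $n$ is the number of free positions, then $\mathbb E(3/4)^n=(1-\kappa^2/4q^2)^{|\mathcal I|}$. For large $C_2$ this is less than $\mathbb P(\omega,\tilde\omega\in W')$. So, for some choice of the free positions and the other digits, more than $3^n$ of the pairs $(\xi,\tilde\xi)\in\{0,1\}^n\times\{0,1\}^n$ give two points of $W'$. Two of these pairs have the same difference $\xi-\tilde\xi$. This produces $\omega,\omega',\tilde\omega,\tilde\omega'\in W'$, agreeing outside $\mathcal I$, with
$$\tilde\omega-\tilde\omega'=\gamma(\omega-\omega')\ne0.$$

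Put $y=\theta(\omega)-\theta(\omega')$. By (6) with $i=m/\sigma$, squared if $\sigma=2$,
$$\theta(\tilde\omega)-\theta(\tilde\omega')=\gamma^\sigma y,\qquad m\le v(y)\le m+O(\log K).$$
By (4), both $yB_0$ and $\gamma^\sigma yB_0$ are covered by $\lesssim1$ translates of $T$. By thinness and (5), $|yB_0|\gtrsim e^{\lambda m}\gtrsim|T+yB_0|$. Hence $T$ is covered by $\lesssim1$ translates of $yB_0-yB_0$. Multiplying by $\gamma^\sigma$ gives $\|\gamma^\sigma\|=O(\log K)$, and (7) follows.

**Step 4: a double count.** Fix the first $m$ digits so that $W'$ has conditional probability $\gtrsim1$. Let $s=\lceil\kappa^{-1}\log(8q/\varepsilon)\rceil$, and take independent samples $\omega_1,\dots,\omega_{2s}$ with these first digits. For $\gamma_1,\dots,\gamma_s\in k$, formula (6) gives
$$\Omega:=\sum_{i\le s}\gamma_i\big(\phi(\omega_i)-\phi(\omega_{s+i})\big)=\tau_3x^m\zeta,$$
where $\zeta=x^{-m}\sum\gamma_i(\omega_i-\omega_{s+i})\in\mathcal O/x^m\mathcal O$ has independent digits.

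Consider a position where $\omega$ has digit law $\mu$. By Fourier inversion, the corresponding digit of $\zeta$ has density at most $1+\sum_{\xi\ne0}\prod_i|\hat\mu(\gamma_i\xi)|^2$ relative to the uniform law. By Parseval, the average of this sum over $(\gamma_i)\in k^s$ is at most $qe^{-\kappa s}\le\varepsilon/8$. So we can fix the $\gamma_i$ so that $\zeta$ has density at most $e^{\varepsilon m/8}$.

Let $\mathcal X$ count the pairs $(z,z')\in Z^2$ with $\Omega(z-z')\in4S$. Put $Z^*=\bigcap_iZ_{\omega_i}$, taking $Z_\omega$ empty outside $W'$. Hölder's inequality gives $\mathbb E|Z^*|\ge K^{-O(s)}n_2$. By (4) and (7), $\Omega Z^*$ is covered by $K^{O(sH)}$ translates of $T$. Since $T-T\subset4S$, Cauchy–Schwarz gives
$$\mathbb E\mathcal X\ge K^{-O(sH)}n_2^2.$$

For an upper bound we may assume $v(\tau_3)\le m/4$, since otherwise the lemma holds. There are $\lesssim n_2^2e^{-\beta m/2}$ pairs with $v(z-z')\ge m/2$. For any other pair, $\tau_3x^m(z-z')$ has valuation $i\le\ell-m/4$. By (5), that pair is counted with probability
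$$\lesssim e^{\varepsilon m/8}(e^\lambda/q)^{\ell-i}\le e^{-\varepsilon m/8}.$$
Thus $\mathbb E\mathcal X\lesssim n_2^2e^{-\varepsilon m/8}$. Comparing the two bounds gives $\log K\gg\varepsilon\ell/(sH)$. ∎

## 5. Projection estimates

For discrete random variables, let $I(Y\mid Z)$ be the random variable $-\log\mathbb P(Y=y\mid Z=z)$, evaluated at the actual outcome $(y,z)$. Say that a statement holds *typically* if it fails with probability $O(e^{-L})$. Typically,
$$I(Y\mid Z,Z')\le I(Y\mid Z)+L,\tag{8}$$
because $\exp(I(Y\mid Z,Z')-I(Y\mid Z))$ has mean at most 1. Also, suppose that for each value of $Z$ a set of at most $n$ values of $Y$ is specified. Typically, if $Y$ lies in that set then
$$I(Y\mid Z)\le\log n+L.\tag{9}$$

In this section $w\in\mathcal O$ has independent $\kappa$-spread digits. Only $w$ modulo $x^\ell$ enters the statements. The polynomial $Q=Q_0+Q_1X+Q_2X^2\in M[X]$ and the vector $Y\in M^3$ are random, with arbitrary laws, and independent of $w$.

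Call elements of $\mathcal O$ *separated* if they are pairwise distinct modulo $x^D$. Two independent copies of $w$ fail to be separated with probability at most $e^{-4L}$.

**Lemma 9.** For any $\ell\ge1$, the following hold typically.

(a) $I(Q(w)\mid w)\ge\frac13I(Q)-O(\Delta)$.

(b) In characteristic 2, $I(Q(w)\mid w)\ge\frac12I(Q\mid Q_1)-O(\Delta)$.

(c) $I(\pi_wY\mid w)\ge\frac23I(Y)-O(\Delta)$, where $\pi_w$ is the quotient map by $M\cdot(-w^2,w,1)$.

*Proof.* In (b), by (8) we may condition on $Q_1$ and consider the map $(Q_0,Q_2)\mapsto Q_0+w^2Q_2$. Each case then concerns a law $\nu$, linear maps $p_w$ with image laws $\nu_w$, and a constant $\alpha=\frac13,\frac12,\frac23$. Take $n=3,2,3$ respectively. We claim that for separated $w_1,\dots,w_n$,
$$\sum_y\prod_{i\le n}\nu_{w_i}(p_{w_i}y)^{1/(n\alpha)}\le q^{8D}.\tag{10}$$

In (a) and (b) the exponent is 1. The map $(p_{w_i})_i$ has determinant a Vandermonde or $(w_1-w_2)^2$, so its kernel has size at most $q^{3D}$. This gives (10).

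In (c), the map $\mathcal V(t_1,t_2,t_3)=\sum t_i(-w_i^2,w_i,1)$ has kernel and cokernel of size at most $q^{3D}$. On a coset $y_0+\operatorname{im}\mathcal V$, the function $f_i=\nu_{w_i}(\pi_{w_i}(y_0+\mathcal V(t_1,t_2,t_3)))$ does not depend on $t_i$. Its sum over the other two variables is at most $q^{3D}$. The Loomis–Whitney inequality $\sum\prod f_i^{1/2}\le\prod(\sum f_i)^{1/2}$, summed over cosets, gives (10).

Call $(y,w)$ bad if $\nu(y)\le e^{-3L}q^{-8D}\nu_w(p_wy)^{1/\alpha}$. By Jensen's inequality, $\mathbb P(\text{bad})^n$ is at most the probability that $y$ is bad for $n$ independent copies of $w$. By (10) this is at most $3e^{-4L}+e^{-3L}$. ∎

**Proposition 10.** For $0<\varepsilon\le1/2$ there is $c_0=c_0(q,\kappa,\varepsilon)\in(0,\varepsilon^2/P]$, at least $c(\kappa,\varepsilon)P^{-2}$ for prime $q$, with the following property. Suppose $4\mid\ell$ and $C_1\Delta\le g\le2c_0\ell$, where $C_1$ is a large absolute constant. Let $0\le\lambda\le P-\varepsilon$ and $\varepsilon\le\beta\le P$. Outside an event of probability $O(\ell e^{-L})$, either of the following conditions implies $I(Q(w)\mid w)>\lambda\ell+g$.

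(i) $\beta=\lambda$, and $I(Q\bmod x^i)\ge3\lambda i-g$ for all $i\le\ell$.

(ii) $\operatorname{char}k=2$, and for all $i\le\ell$,
$$I(Q\bmod x^i)\ge(2\lambda+\beta)i-g,\qquad|I(Q_1\bmod x^i)-\beta i|\le g.$$

*Proof.* Apply Lemma 9(a) or (b) modulo each $x^i$. Outside probability $O(\ell e^{-L})$, either condition implies $I(Q(w)\bmod x^i\mid w)\ge\lambda i-2g$ for all $i$.

Let $\nu$ and $\nu_w$ be the laws of $Q$ and $Q(w)$. If the conclusion fails, then $Q(w)$ belongs to
$$E_w=\{y:\ \nu_w(y)\ge e^{-\lambda\ell-g},\ \ \nu_w(y+x^iM)\le e^{-\lambda i+2g}\text{ for all }i\}.$$
This set is $(\lambda,e^{3g})$-thin. In case (ii), $Q_1$ similarly belongs to a fixed $(\beta,e^{2g})$-thin set $Z_0$. Let $\mathcal E$ be the set of $(Q,w)$ satisfying these memberships and $\nu(Q)\le e^{-(2\lambda+\beta)\ell+g}$. It suffices to show $\mathbb P(\mathcal E)<2e^{-L}$.

Suppose not. With probability at least $16e^{-4L}-6e^{-4L}$, four independent copies $w,w_1,w_2,w_3$ are separated and all pair with $Q$ in $\mathcal E$. Fix $w_1,w_2,w_3$ and the first $D$ digits $w^*$ of $w$ so that the conditional probability is at least $e^{-4L}$. Write $w=w^*+x^D\omega$.

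Put $y_1=Q(w_1)$ and $y_2=Q(w_2)$. Put $y_3=Q(w_3)$ in case (i) and $y_3=Q_1$ in case (ii). The map $Q\mapsto(y_1,y_2,y_3)$ has kernel of size at most $q^{3D}$. In case (i), express $Q(w)$ in terms of the $y_i$ by Lagrange interpolation, and clear the Vandermonde denominator. In case (ii), use
$$(w_1-w_2)^2Q(w)=(w-w_2)^2y_1+(w-w_1)^2y_2+(w_1-w_2)(w-w_1)(w-w_2)y_3.$$

We have $w-w_i=(w^*-w_i)(1+\eta_i\omega)$, where $\eta_i=x^D/(w^*-w_i)\in x\mathcal O$ and $v(\eta_i-\eta_j)<2D$ for $i\ne j$. In case (ii), redefine $\eta_3=\eta_2$. Both identities become
$$\frac{V\,Q(w)}{(1+\eta_2\omega)(1+\eta_3\omega)}=V_1y_1+\theta(\omega)V_2y_2+\phi(\omega)V_3y_3,$$
with $\sigma=1$ in case (i) and $\sigma=2$ in case (ii). The elements $V,V_1,V_2,V_3$ do not depend on $\omega$ and have valuation at most $3D$.

Take $A=V_1E_{w_1}$, $B=V_2E_{w_2}$, and $Z=V_3E_{w_3}$ or $V_3Z_0$. As target set take the corresponding dilate of $E_w$. The expected number of triples in Lemma 8 is at least $e^{(2\lambda+\beta)\ell-g-4L}q^{-12D}$. So its hypotheses hold with $K=e^{O(g)}$. This is a contradiction if $c_0$ is a small enough multiple of $c_1$. ∎

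## 6. The information profile of the walk

For $j\le i+l$, define the group
$$J(i,j,l)=\Big\{\begin{pmatrix}a&b\\c&d\end{pmatrix}\in G:\ b\in x^i\mathcal O,\ \ a,d\in1+x^j\mathcal O,\ \ c\in x^l\mathcal O\Big\}.$$
Call $(r,j)$ *admissible* if $j=r$, or if $\operatorname{char}k=2$ and $j\le r\le2j$. We have
$$u(-w)\begin{pmatrix}a&b\\c&d\end{pmatrix}u(w)=\begin{pmatrix}a-wc&b+(a-d)w-cw^2\\c&d+wc\end{pmatrix}.\tag{11}$$
In characteristic 2 we also have
$$a(a-d)=(a-1)^2+bc.\tag{12}$$
Hence $u(w)$ normalises $J(r,j,r)$ for admissible pairs. Define the random numbers
$$F_n(r,j)=I\big(\Lambda_nJ(r,j,r)\big),\qquad F_n(r)=F_n(r,r).$$

**Proposition 11.** Outside an event of probability $O(N^Ce^{-L})$, the following hold for all $n\le N$. We have $\operatorname{ht}\Lambda_n<D$. Write $F=F_n$. All pairs below are admissible with entries in $[D,2N]$, and the inequalities in (P1)–(P4) hold up to an additive error $O(\Delta)$.

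**(P1)** $F$ is nonnegative and nondecreasing in both variables. Also $F(r)\le3Pr$, and $F(r)\ge\kappa r$ if $r\le n$. For $r\le r'$ and $j\le j'$,
$$F(r',j')-F(r,j)\le2P(r'-r)+P(j'-j),$$
$$F(r',j')-F(r,j')\le F(r',j)-F(r,j).$$

For $r\le N$, $4\mid\ell$ and $D\le\ell\le j/2$, there are numbers $U^\pm$, depending on $n,r,j,\ell$, with the following properties.

**(P2)** $F_{n+\ell}(r,j)\ge F(r,j)+U^+-U^-$.

**(P3)** If $j=r$, then $U^-\le\frac13(F(r)-F(r-\ell))$. In odd characteristic, $U^+\ge\frac13(F(r+\ell)-F(r))$.

**(P4)** In characteristic 2,
$$U^+\ge\tfrac12(F(r+\ell,j)-F(r,j))\quad\text{if }r+\ell\le2j,$$
$$U^-\le\tfrac12(F(r,j)-F(r-\ell,j))\quad\text{if }r-\ell\ge j.$$

**(P5)** Let $1/\varepsilon\ge2$ be an integer, and suppose $g=c_0(q,\kappa,\varepsilon)\ell\ge C_1\Delta$. Let $0\le\lambda\le P-\varepsilon$ and $\varepsilon\le\beta\le P$. Then $U^+\ge\lambda\ell+g$ in either of these cases:

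- The characteristic is odd, $\lambda\ge\varepsilon$, and $F(r+i)-F(r)\ge3\lambda i-g$ for $0\le i\le\ell$.
- The characteristic is 2, $r=2j$, and for $0\le i\le\ell$,
$$F(r+i,j+\lceil i/2\rceil)-F(r,j)\ge(2\lambda+\beta)i-g,$$
$$|F(r,j+\lceil i/2\rceil)-F(r,j)-\beta i|\le g.$$

*Proof.* We use Lemma 5 and a union bound over polynomially many typical statements. By (3), at heights below $D$, a subgroup of $G_D$ is identified with each of its orbits once a base point is chosen. In particular, the orbits of a point under two such subgroups meet in its orbit under their intersection.

*Proof of (P1).* The last inequality follows from this remark and (8). The upper bounds follow from (9) by counting orbits.

For the lower bound, condition on $\Lambda=\Lambda_{n-r}$. Suppose two $r$-digit strings satisfy $\Lambda\mathbf s_r(w)G_r=\Lambda\mathbf s_r(w')G_r$. Then $u(w')hu(-w)$ stabilises $\Lambda$ for some $h\in J(2r,r,0)$. This element sends $(w,1)^T$ to $(w',1)^T$ modulo $x^r$, so together with $w$ it determines $w'$. By (3), each orbit has conditional probability at most $q^{D+2}e^{-\kappa r}$. Now apply (8).

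*Proof of (P2).* Let $w=\sum_{i<\ell}a_{n+i}x^i$, and put $\Phi(i,j,l)=I(\Lambda_nu(w)J(i,j,l)\mid w)$. Then $\Phi(r,j,r)=F(r,j)$. Define
$$U^+=\Phi(r+\ell,j,r)-F(r,j),\qquad U^-=F(r,j)-\Phi(r,j,r-\ell).$$
We have
$$\Lambda_{n+\ell}J(r,j,r)=\Lambda_nu(w)J(r+\ell,j,r-\ell)\operatorname{diag}(x^\ell,1).$$
So (8) gives $F_{n+\ell}(r,j)\ge\Phi(r+\ell,j,r-\ell)-L$. The groups $J(r+\ell,j,r-\ell)$ and $J(r,j,r)$ lie in $J(r,j,r-\ell)$ and intersect in $J(r+\ell,j,r)$. A second use of (8) gives
$$\Phi(r+\ell,j,r)-\Phi(r+\ell,j,r-\ell)\le U^-+L.$$
Together these prove (P2).

*The bounds on $U^+$.* Condition on the orbit $\Lambda_nJ(r,j,r)$ and fix a base point $\Lambda^0$ in it. Write $\Lambda_n=\Lambda^0h$ with $h=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in J(r,j,r)$, and put
$$Q(X)=x^{-r}\big(b+(a-d)X-cX^2\big)\bmod x^\ell.$$
Since $j\ge\ell$, the upper right entry modulo $x^{r+\ell}$ is a homomorphism on $J(r,j,r)$, with kernel $J(r+\ell,j,r)$. By (11), $U^+=I(Q(w)\mid w)$ for the conditional law. The lower left entry is additive in the same way, so (11) with $w=1$ shows that $h\mapsto Q$ is a homomorphism. Its kernels are as follows.

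- In odd characteristic, $Q\bmod x^i$ has kernel $G_{r+i}$. So $I(Q\bmod x^i)=F(r+i)-F(r)$.
- In characteristic 2 with $r+\ell\le2j$, formula (12) gives $Q_1=0$, and $Q$ has kernel $J(r+\ell,j,r+\ell)$.
- In characteristic 2 with $r=2j$, formula (12) gives $Q_1=((a-1)/x^j)^2$. So $Q\bmod x^i$ has kernel $J(r+i,j+\lceil i/2\rceil,r+i)$, and $Q_1\bmod x^i$ has kernel $J(r,j+\lceil i/2\rceil,r)$.

Lemma 9(a),(b) gives the bounds on $U^+$ in (P3) and (P4). For (P5), apply Proposition 10 with $2g$ in place of $g$, on a $1/N$-net of the parameters $\lambda,\beta$. The statement is vacuous unless $P$ and $1/\varepsilon$ are at most $N$, so there are polynomially many cases.

*The bounds on $U^-$.* In (P4), $U^-$ equals $F(r,j)-F(r-\ell,j)$ minus the value of $U^+$ at $(r-\ell,j)$. So the bound follows from the one just proved.

For (P3), condition on $\Lambda_nG_{r-\ell}$ and write
$$h\equiv1+x^{r-\ell}\begin{pmatrix}y_1&y_0\\y_2&-y_1\end{pmatrix}\pmod{x^r},\qquad Y=(y_0,y_1,y_2)\in M^3.$$
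Then $I(Y)=F(r)-F(r-\ell)$. By (11), the group $u(w)J(r,r,r-\ell)u(-w)$ corresponds to $M\cdot(-w^2,w,1)$. Thus $U^-=I(Y)-I(\pi_wY\mid w)$, and Lemma 9(c) applies. ∎

## 7. Almost full dimension

Fix $\varepsilon=1/\lceil160/\kappa\rceil$.

**Proposition 12.** There is $\delta$ as in Theorem 2 such that, if $L=\delta N\ge1$, there is a deterministic $r\in[8D,N]$ for which
$$F_{N-r}(r)\ge(3P-5\varepsilon)r$$
at every outcome satisfying Proposition 11.

### Proof in odd characteristic

Take $\ell$ divisible by 4 and comparable to $c\,c_0^2N/P^2$, with $c=c(\kappa)$ small. Put $g=c_0\ell$. Take $\delta=c'(\kappa)c_0^3/P^3$, with $c'$ so small that $g\ge C_1\Delta$ and all errors in Proposition 11 are at most $g/100$. For prime $q$ this gives $\delta\gg_\kappa P^{-9}$.

Put $R_0=150P\ell/c_0$ and $R_1=3PR_0/\kappa$. Let $\Gamma(r)=r-r^2/(2R_0)$ for $r\le R_0$, and $\Gamma(r)=R_0/2$ for $r\ge R_0$. For $0\le\tau\le\tau_*:=3P-6\varepsilon$, define
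$$\psi_\tau(r)=3\varepsilon r+\tau\Gamma(r)-6P\ell.$$
By (P1) and nonnegativity, the inequality $F_n(r)\ge\psi_\tau(r)$ holds for $r\le n$ whenever $\tau=0$, or $r\le2\ell$, or $r\ge R_1$.

Suppose $n\ge R_1+\ell$ and $F_n\ge\psi=\psi_\tau$ on $[1,n]$. We claim that
$$F_{n+\ell}(r)\ge\psi(r)+g/10\qquad(2\ell\le r\le R_1).$$
Put $\lambda=\psi'(r)/3\in[\varepsilon,P-\varepsilon]$. By the choice of $R_0$,
$$\psi(r+i)\ge\psi(r)+3\lambda i-g/100\qquad(|i|\le\ell).$$

If $F_n(r)\ge\psi(r)+g/2$, then (P2) and (P3) give
$$F_{n+\ell}(r)\ge\tfrac13\big(F_n(r-\ell)+F_n(r)+F_n(r+\ell)\big)-\tfrac{3g}{100}\ge\psi(r)+\tfrac g6-\tfrac{4g}{100}.$$
Otherwise $F_n(r+i)-F_n(r)\ge3\lambda i-g$ for $0\le i\le\ell$. Then (P5) applies, and
$$F_{n+\ell}(r)\ge\tfrac23F_n(r)+\tfrac13F_n(r-\ell)+\lambda\ell+g-\tfrac{2g}{100}\ge\psi(r)+\tfrac g2.$$
This proves the claim.

Since $\Gamma\le R_0/2$, we can increase $\tau$ by $g/(5R_0)$ every $\ell$ steps. So we reach $\tau_*$ within $T=\lceil15PR_0/g\rceil=O(P^2/c_0^2)$ rounds. Take $r=\lceil6P\ell/\varepsilon\rceil$, which is at least $8D$. For small $c$ we have $T\ell+r+R_1+\ell\le N$. Starting at time $N-r-T\ell$ gives
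$$F_{N-r}(r)\ge(3P-3\varepsilon)r-\frac{3Pr^2}{2R_0}-6P\ell\ge(3P-5\varepsilon)r,$$
where the last step uses $c_0\le\varepsilon^2/P$. ∎

### Proof in characteristic 2

Here $q$ is fixed, so we can use compactness. It suffices to find $b=b(q,\kappa)\ge4$ such that the conclusion holds at the scale $s=b!\,D$ whenever $N\ge bs$. That inequality holds once $\delta$ is small.

Suppose there is a counterexample for every $b$. Along a subsequence, the limits
$$f(\tau,r,j)=\lim F_{N+\tau s}(rs,js)/s$$
exist for all rational $\tau\le0$ and $0<j\le r\le2j$, and $f(-1,1,1)<3P$. The errors $O(\Delta)/s$ tend to zero.

By (P1), $f(\tau,\cdot,\cdot)$ extends to a nondecreasing Lipschitz function on the cone $j\le r\le2j$, with Lipschitz constant independent of $\tau$. The convergence is locally uniform in $(r,j)$. Also $\kappa r\le f(\tau,r,r)\le3Pr$, and increments in $r$ are nonincreasing in $j$.

Write $f$ and $f^+$ for the values at times $\tau$ and $\tau+\ell$. For rational parameters with $\ell\le j/2$, properties (P2)–(P5) give the following.

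**(A)** If $j+\ell\le r\le2j-\ell$, then $f^+(r,j)\ge\frac12f(r-\ell,j)+\frac12f(r+\ell,j)$.

**(B)** $f^+(r,r)\ge f(r,r)+\frac12[f(r+\ell,r)-f(r,r)]-\frac13[f(r,r)-f(r-\ell,r-\ell)]$.

**(C)** Let $r=2j$, let $1/\varepsilon'\ge2$ be an integer, and let $0\le\lambda\le P-\varepsilon'$ and $\varepsilon'\le\beta\le P$. Put $c_0'=c_0(q,\kappa,\varepsilon')$. Suppose that for all real $i\in[0,\ell]$,
$$|f(r+i,j+i/2)-f(r,j)-(2\lambda+\beta)i|<c_0'\ell,$$
$$|f(r,j+i/2)-f(r,j)-\beta i|<c_0'\ell.$$
Then $f^+(r,j)\ge\frac12f(r,j)+\frac12f(r-\ell,j)+\lambda\ell+c_0'\ell$.

All these properties survive rescaling and locally uniform limits. For (C), this is because the hypothesis is open and the conclusion is closed.

*A stationary profile.* Fix $j<r<2j$ and iterate (A) $n$ times with $\ell=T/n$. This bounds $f(\tau+T,r,j)$ below by the average of $f(\tau,\cdot,j)$ over the endpoint of an $n$-step random walk from $r$ with steps $\pm T/n$. Paths that leave the permitted interval are discarded, using $f\ge0$. The maximal displacement tends to zero in probability as $n\to\infty$. So $f$ is nondecreasing in $\tau$, including on the boundary by continuity.

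Put $\Psi=\lim_{\tau\to-\infty}f$. Then $\Psi(1,1)<3P$, and (A)–(C) hold with $f=f^+=\Psi$.

*Its slope.* By (A), $\Psi$ is concave in $r$. Its right derivative $\partial_r\Psi$, defined for $j\le r<2j$, is therefore nonincreasing along horizontal and vertical segments. Let its infimum be $2\lambda\ge0$. Any given point of this region can be joined to every point with sufficiently large $j$ by an increasing staircase inside the region. Hence $\partial_r\Psi\to2\lambda$ uniformly as $j\to\infty$.

By (B), $\Psi(r,r)-\Psi(r-\ell,r-\ell)\ge3\lambda\ell$. So $\Psi(r,r)\ge3\lambda r$, and in particular $\lambda<P$.

*The contradiction.* A subsequential limit of $\Psi(nr,nj)/n$ has the form
$$\Psi_\infty(r,j)=2\lambda r+\Xi(j),$$
where $\Xi$ is $P$-Lipschitz and $\Xi(0+)=0$. Since $\Psi_\infty(1,1)\ge\max(3\lambda,\kappa)>2\lambda$, we have $\Xi(1)>0$. So $\Xi'(j_0)=2\beta>0$ at some point $j_0>0$.

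Choose $\varepsilon'\le\min(\beta,P-\lambda)$. Take a small rational $\ell$, a rational $j$ within $\ell$ of $j_0$, and $r=2j$. Both expressions in the hypothesis of (C) are $o(\ell)$, uniformly in $i$. So (C) gives
$$\Psi_\infty(r,j)\ge\Psi_\infty(r,j)+c_0'\ell,$$
which is absurd. ∎

## 8. Proof of Theorem 4

We may assume $L=\delta N\ge1$. If $d>D$, the result follows from Lemma 5 and $q^{1-d}\le e^{-L}$. So let $d\le D$, and take $r$ from Proposition 12.

Define $f$ as in Lemma 7, using the digits $a_{N-r},\dots,a_{N-1}$. Then
$$\mathbb P(\operatorname{ht}\Lambda_N\ge d)=\mathbb Ef(\Lambda_{N-r}).$$
Call a $G_r$-orbit *bad* if $|f-q^{1-d}|>e^{-\kappa r/32}$ on it. The values of $\Lambda_{N-r}$ of height below $D$ lie in at most $D$ orbits of $G$, and $|G/G_r|\le q^{3r}$. By Lemma 7 and Chebyshev's inequality, these contain at most $Dq^{3r}e^{-\kappa r/16}$ bad $G_r$-orbits.

By Propositions 11 and 12, outside probability $O(N^Ce^{-L})$ the lattice $\Lambda_{N-r}$ has height below $D$ and lies in a $G_r$-orbit of probability at most $q^{-3r}e^{\kappa r/32}$. Therefore
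$$\big|\mathbb P(\operatorname{ht}\Lambda_N\ge d)-q^{1-d}\big|\le O(N^Ce^{-L})+(D+1)e^{-\kappa r/32}.$$
Since $\kappa r/32\ge\kappa D/4\ge L=\delta N$, the theorem follows. ∎
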